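\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\nT}{\mathbb T}
\newcommand{\nZ}{\mathbb Z}
\newcommand{\nR}{\mathbb R}
\newcommand{\nC}{\mathbb C}
\newcommand{\bu}{\mathbf u}
\newcommand{\bx}{\mathbf x}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Blow-up for the 3D inviscid Hasegawa-Mima equations]{Finite-time blow-up for the inviscid three-dimensional Hasegawa-Mima equations}
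\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The inviscid three-dimensional Hasegawa-Mima equations describe drift waves coupled to ion-acoustic waves in a magnetized plasma. Their global regularity has been an open problem. We prove that smooth periodic solutions of these equations, with no forcing and no boundary, can blow up in finite time. Initial data that blow up exist in every $C^\infty$ neighborhood of the state of rest, and of every zonal flow. The singularity forms at a single point, where the vorticity and the horizontal gradient of the parallel velocity become unbounded. The velocity remains bounded in every H\"older space of exponent less than one. The same results hold for the inviscid, isothermal case of the reduced model of rapidly rotating convection. The proof uses a cascade of short waves. Its main tool is an estimate for the system linearized about a strong wave, in which the growth rate does not depend on the strength of the wave.
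\end{abstract}
\maketitle

\section{Introduction}

In a magnetized plasma, electrostatic drift waves interact with ion-acoustic waves that travel along the field lines. The basic inviscid description of this interaction is the three-dimensional Hasegawa-Mima system (see \cite{HM,MH,CFT}):
\begin{subequations}\label{HM}
\begin{align}
\partial_t(\Delta_h\phi-\kappa\phi)+J(\phi,\Delta_h\phi)+v_d\,\partial_y\phi-\partial_zv&=0,\\
\partial_tv+J(\phi,v)+\partial_z\phi&=0.
\end{align}
\end{subequations}
Here $J(f,g)=\partial_xf\,\partial_yg-\partial_yf\,\partial_xg$ and $\Delta_h=\partial_x^2+\partial_y^2$. The potential $\phi$ determines the horizontal velocity $\bu=\nabla_h^\perp\phi=(-\partial_y\phi,\partial_x\phi)$ and the vorticity $\Delta_h\phi$. The function $v$ is the velocity parallel to the magnetic field, and $v_d\in\nR$ is the drift velocity. The plasma model has $\kappa=1$. We allow every $\kappa\ge0$, since for $\kappa=v_d=0$ system \eqref{HM} is the inviscid, isothermal case of the reduced equations of rapidly rotating Rayleigh-B\'enard convection \cite{JKMW,SJKW}. We work in $\nT^3=(\nR/2\pi\nZ)^3$. This covers all periodic cubes, because the rescaling $(\bx,\phi,v)\mapsto(s\bx,s^2\phi,sv)$ changes only $\kappa$ and $v_d$.

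The term $\partial_zv$ acts as a vortex stretching term, and the known global regularity theorems concern modifications of \eqref{HM}. Cao, Farhat and Titi \cite{CFT} introduced a pseudo-Hasegawa-Mima model, in which $\partial_z\phi$ is replaced by a multiple of $-\partial_z\Delta_h\phi$. Two combinations of $v$ and the vorticity are then transported, and they proved that this model is globally well-posed. Cao, Guo and Titi \cite{CGT1,CGT2} proved global regularity after adding horizontal viscosity and a weak vertical dissipation. The question for the original system is recorded as open in \cite{CGT1,CGT3}.

In this paper we show that global regularity fails for \eqref{HM}. Every pair $(\Phi(x),V(x))$ is a steady solution, which we call a zonal flow. The state of rest is an example. We prove in Theorem \ref{main} that, for all $\kappa\ge0$ and $v_d\in\nR$, every $C^\infty$ neighborhood of every smooth zonal flow contains an initial datum whose solution has a finite lifespan $T_*$, with
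\[
\int_0^{T_*}\|\Delta_h\phi(t)\|_{L^\infty}\,dt=\int_0^{T_*}\|\nabla_hv(t)\|_{L^\infty}\,dt=\infty .
\]
The solution stays smooth up to time $T_*$ away from one point, and $(\bu,v)$ stays bounded in $C^\gamma$ for all $\gamma<1$. In particular, there is no global regularity even for small data. We also prove, in Theorem \ref{dense}, that the smooth data that blow up before any prescribed time are dense in the $C^\gamma$ norm of $(\bu,v)$. We do not prove that the singularity is stable, and we make no claim about the equations with horizontal viscosity.

Much has recently been learned about singularities of related equations. For the Euler equations, Elgindi \cite{El} obtained blow-up from $C^{1,\alpha}$ data, and Chen and Hou \cite{CH} from smooth data in the presence of a boundary. C\'ordoba and Mart\'inez-Zoroa developed constructions in which each of infinitely many layers amplifies the next one; see \cite{CM,CMZ}. Alp\"oge and Buckmaster \cite{AB} carried out such a construction for the Boussinesq system with a smooth force. Blow-up for the unforced Euler equations from smooth data was obtained by OpenAI \cite{OAI} (see also the exposition \cite{Zh}) and by Alp\"oge, Buckmaster and Coiculescu \cite{ABC}. There are related constructions for the porous media equation \cite{Dai,Zh2}, the two-dimensional Boussinesq system \cite{CHX}, and ideal magnetohydrodynamics \cite{DY}.

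We take from these works the general plan: add one short wave at a time, let the previous wave amplify it, and remove the error by a long expansion and a correction. The idea of starting the next amplification when the vorticity of the current wave returns to zero is used in \cite{AB} and \cite{DY}. The work of Dai and Yang \cite{DY} is the closest to ours in this respect. Our amplitude system \eqref{amp} has the same form as theirs, and \eqref{model} has the same limit as their model equation, up to scaling. The resemblance is natural: if $\kappa=v_d=0$, solutions of \eqref{HM} that depend only on $(t,x,y+z)$ solve a stably stratified Boussinesq system. Our solutions do not have this symmetry. We use the vertical wave number as a free parameter, which allows us to prescribe the gain at each step. The growth is a form of the parallel velocity shear instability \cite{DA}, and the expansion follows classical geometric optics \cite{FV,LH,Ch}.

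The main difficulty is the non-oscillating flow that each wave generates. It evolves by the system linearized about the previous wave, for which the energy inequality allows much more growth than the new wave gains. In \cite{OAI,ABC,DY} this flow is controlled by a boundary value problem in time, which is coercive because of a one-sided bound on a pressure Hessian. System \eqref{HM} carries waves of arbitrarily high temporal frequency, which obstruct this kind of coercivity. We solve the Cauchy problem instead. We use functions whose radius of analyticity along the phase surfaces of the previous wave is much larger than its wavelength. In this class the wave has no effect on the growth rate, and no sign condition is needed. Tangential analyticity is a familiar tool for thin vortex layers \cite{CLS,EFM}, and its persistence in Lagrangian coordinates was studied in \cite{CKV}. Here the ion-acoustic terms require an additional argument, since they do not follow the particles.

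Section 2 contains the notation and some elementary facts. In section 3 we prove the estimate for the linearized system. In section 4 we use it to construct exact oscillating solutions. In section 5 we show that each wave amplifies a successor, and we prove the blow-up theorems.

\section{Preliminaries}

We write $U=(\phi,v)$ and $A=\kappa-\Delta_h$. For plane vectors, $e^\perp=(-e_2,e_1)$ and $e\times e'=e^\perp\cdot e'$. A Jacobian has zero average in $(x,y)$, and it does not change when functions of $(t,z)$ are added to its arguments. Hence the horizontal averages decouple from \eqref{HM}. \emph{All our solutions and data have zero horizontal average}, so $A$ is invertible also for $\kappa=0$. Smooth solutions are unique, since Gronwall's lemma applies to $\langle A\psi,\psi\rangle+\|w\|_{L^2}^2$ for the difference $(\psi,w)$ of two solutions.

Each step of the construction depends on one large parameter $P$. We let
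\begin{equation}\label{scales}
N,\quad \ell,\quad G,\quad B,\quad r^{-1},\quad \lambda
\end{equation}
be the integers $\lceil\exp((\log P)^j)\rceil$ for $j=2,3,4,5,6,7$, in this order. The parameter of the next step is $P^+=e^N$, and its scales are denoted by $N^+,\dots,\lambda^+$. The wave will have frequency $\lambda$ and gradient of size $G$, and it will amplify its successor by about $e^{\sqrt\ell}$.

The letters $C$ and $c$ denote positive constants that depend only on $\kappa$ and $v_d$. All statements hold for $P$ larger than such a constant. We use constantly that \emph{each member of the list $P,N,\ell,G,B,r^{-1},\lambda,P^+$ exceeds any fixed power of the preceding one}, and that
\begin{equation}\label{scales2}
\log\lambda\le P,\qquad \lambda^Ce^{P^C}\le P^+,\qquad \log\lambda^+\le 2N^7 .
\end{equation}

A function on a subset of $[0,T]\times(\nC^3/2\pi\nZ^3)$ is called \emph{analytic} if it is continuous in $(t,a)$, holomorphic in $a$, and real for real $a$. We write $a=(a_h,a_3)$, and $\cS(\sigma)=\{|\im a|<\sigma\}$.

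\begin{definition}
A \emph{$P$-frame} $(U,X,T)$ consists of a time $T\le P$, a smooth solution $U$ of \eqref{HM} on $[0,T]$, and volume-preserving diffeomorphisms $X(t,a)=(X_h(t,a),a_3)$ of $\nT^3$ with $\partial_tX_h=\bu\circ X$. We require that $X-a$ and $U\circ X$ be periodic, and that they extend to analytic functions bounded by $P$ on $[0,T]\times\cS(1/P)$.
\end{definition}

When a frame is given, we regard all functions as functions of $(t,a)$. Then $\partial_t$ is taken at fixed $a$, so it is the material derivative of $U$. The symbols $\nabla=(\partial_x,\partial_y,\partial_z)$, $\nabla_h$, $\Delta_h$ and $A$ keep their Eulerian meaning; thus $\nabla=(\partial X/\partial a)^{-T}\nabla_a$. The vector fields $\partial_x$, $\partial_y$ and $\partial_z-\partial_{a_3}$ are divergence free and contain only the derivatives $\nabla_{a_h}$. The Jacobian $J$ has the same expression in $a_h$ as in $(x,y)$. By Cauchy's estimate, the coefficients of all these operators, their time derivatives, and any fixed number of $a$-derivatives of these, are bounded by $P^C$ on $\cS(1/(2P))$. Identities between these operators extend to complex $a$ by analytic continuation.

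For $W=(\psi,w)$, the sum $U+W$ solves \eqref{HM} if and only if
\begin{equation}\label{pert}
\cE(W):=\cL W+\cQ(W,W)=0,
\end{equation}
where
\begin{align*}
\cL W&=\big(\partial_t(A\psi)+\partial_zw+J(\psi,A\phi)-v_d\partial_y\psi,\ \ \partial_tw+\partial_z\psi+J(\psi,v)\big),\\
\cQ(W,W)&=\big(J(\psi,A\psi),\ J(\psi,w)\big).
\end{align*}
By the antisymmetry of $J$, the associated symmetric bilinear form is
\begin{equation}\label{Q}
2\cQ(W,\tilde W)=\Big(-\nabla_h\cdot\big[J(\psi,\nabla_h\tilde\psi)+J(\tilde\psi,\nabla_h\psi)\big],\ \ J(\psi,\tilde w)+J(\tilde\psi,w)\Big).
\end{equation}

A vector $k\in\nR^3$ is \emph{admissible} if $K:=\lambda k\in\nZ^3$, $|k|\le P$ and $|k_h|\ge1/P$. We then set
\[
|e|_K=|e|+|K\cdot e|,\qquad \cT(\sigma)=\{|\im a|_K<\sigma\}.
\]
The tube $\cT(\sigma)$ has width about $\sigma$ along the planes $K\cdot a=\text{const}$, and about $\sigma/|K|$ across them. We denote by $\nabla_K$ the triple of $a$-derivatives along an orthonormal basis of $K^\perp$ and along $K/(|K|+|K|^2)$. These three vectors have $|\cdot|_K$-norm one.

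\begin{lemma}\label{tube}
If $f$ is holomorphic on $\cT(\sigma)$, then $|\nabla_Kf|\le C\delta^{-1}\sup|f|$ on $\cT(\sigma-\delta)$. Moreover, $|e\cdot\nabla_af|\le C|e|_K|\nabla_Kf|$ for every vector $e$, and
\begin{equation}\label{null}
|\nabla_af|\le CP\lambda|\nabla_Kf|,\qquad |J(f,g)|\le CP\lambda|\nabla_Kf|\,|\nabla_Kg| .
\end{equation}
\end{lemma}
\begin{proof}
The first assertion is Cauchy's estimate. The coordinates of $e$ in the above basis are at most $|e|_K$, which gives the next two. For the last one, compute $J$ in the orthonormal basis $k_h/|k_h|$, $k_h^\perp/|k_h|$. The first of these vectors has $|\cdot|_K$-norm at most $1+P\lambda$, and the second has norm one.
\end{proof}

It is essential that the bound for $J$ contains only one factor $\lambda$.

To a frame and an admissible $k$ we attach
\[
\xi=\nabla(k\cdot a),\qquad \beta=\xi_3+\xi_h\times\nabla_hv,
\]
and, for each $a$, the \emph{amplitude system} for $p=(p_1,p_2)$:
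\begin{equation}\label{amp}
\partial_tp=\cA p,\qquad \cA=\begin{pmatrix}0&\xi_3\\-\beta/|\xi_h|^2&0\end{pmatrix}.
\end{equation}
For complex $a$, the symbol $|\xi_h|^2$ stands for $\xi_1^2+\xi_2^2$. The solution operator of \eqref{amp} from time $s$ to time $t$ is denoted by $\Psi(t,s,a)$.

\begin{lemma}\label{beta}
The function $\beta(t,a)$ does not depend on $t$.
\end{lemma}
\begin{proof}
Let $S=k\cdot a$, so that $\partial_tS=0$ and $\beta=\partial_zS+J(S,v)$. Commuting the material derivative with $\partial_z$ gives $\partial_t\partial_zS=-J(\partial_z\phi,S)$. On the other hand, $\partial_tJ(S,v)=J(S,\partial_tv)=-J(S,\partial_z\phi)$. The two terms cancel.
\end{proof}

\section{The Linearized System}

In this section we fix a $P$-frame and an admissible $k$. We study the linearization of \eqref{pert} about a given $W=(\psi,w)$:
\begin{equation}\label{lin}
\cL\tilde W+2\cQ(W,\tilde W)=f,\qquad \tilde W(0)=0 .
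\end{equation}
We solve it in the shrinking tubes
\[
\cD_\rho(\sigma)=\{(t,a):\ 0\le t\le T,\ |\im a|_K<\sigma-\rho t/P\}.
\]
The next theorem allows velocity gradients of size $\lambda^{1/8}$, which is far larger than $N$, and yet its constant is only $e^N$.

\begin{theorem}\label{linear}
There is an absolute constant $C_0\ge2$ with the following property. Let $r\le\rho\le1/N$ and $2\rho\le\sigma\le4\rho$. Let $W$ be analytic on $\cD_\rho(\sigma)$, with
\begin{equation}\label{Wsize}
\lambda^2|\nabla_K^j\psi|+\lambda|\nabla_K^jw|\le\lambda^{1/8},\qquad j=0,1,2 .
\end{equation}
Let $f$ be bounded and analytic on $\cD_\rho(\sigma)$, with zero horizontal average. Then \eqref{lin} has an analytic solution $\tilde W$ on $\cD_\rho(\sigma)$, with zero horizontal average, and
\begin{equation}\label{linest}
\sup_{\cD_\rho(\sigma-\delta)}|\tilde W|\le e^N\delta^{-C_0}\sup_{\cD_\rho(\sigma)}|f|,\qquad 0<\delta\le\rho .
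\end{equation}
\end{theorem}

\begin{proof}
{\bf Step 1}: The norms.
We estimate functions on the shifted tori $\nT^3+i\eta$, where $\eta\in\nR^3$ and
\[
d=d(t,\eta):=\sigma-\rho t/P-|\eta|_K>0 .
\]
We identify each of them with $\nT^3$, and write $\|\cdot\|_s$ for the norm of $L^2_{a_3}(H^s_{a_h})$ on it. The coefficients of $A$ and $\partial_z$ are evaluated at $a+i\eta$. Let $A_0$ and $\partial_z^0$ be the same operators with coefficients evaluated at the real point $a$. On functions with zero horizontal average, $A_0$ is self-adjoint and positive, $\partial_z^0$ is skew-adjoint, and they commute.

Composition with the real map $X(t,\cdot)$ changes the norms $\|\cdot\|_s$, $|s|\le3$, by a factor at most $P^C$. The coefficients of $A-A_0$ and their derivatives are $O(P^C\rho)$, and $\rho\le1/N$. A Neumann series therefore gives, for $-3\le s\le0$,
\begin{equation}\label{ell}
\|A_0^{-1}q\|_{s+2}+\|A^{-1}q\|_{s+2}+\rho^{-1}\|(A^{-1}-A_0^{-1})q\|_{s+2}\le P^C\|q\|_s .
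\end{equation}
Since $[\partial,A^{-1}]=-A^{-1}[\partial,A]A^{-1}$, the commutators of $A^{-1}$ and $A_0^{-1}$ with $\partial_t$ or $\partial_{a_j}$ also gain two horizontal derivatives, with norm at most $P^C$. If $q$ is analytic, so is $A^{-1}q$, because $A$ depends holomorphically on complex translations.

We use the unknown $F=(q,\tilde w)$, where $q=A\tilde\psi$, and the norm
\[
\|F\|=\|q\|_{-2}+\|\tilde w\|_{-1}+\lambda^{-1/2}\big(\|q\|_{-1}+\|\tilde w\|_0\big).
\]
System \eqref{lin} is the case $\vartheta=1$ of
\begin{equation}\label{homot}
\partial_tF+\vartheta\,\cG F=f,\quad F(0)=0,\qquad \cG F=\partial_z(\tilde w,A^{-1}q)+\cB F,
\end{equation}
where $0\le\vartheta\le1$ and $\cB F=(J(\tilde\psi,A\phi)-v_d\partial_y\tilde\psi,\,J(\tilde\psi,v))+2\cQ(W,\tilde W)$. All estimates below are uniform in $\vartheta$.

{\bf Step 2}: The terms that contain $W$.
We claim that
\begin{equation}\label{B}
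\|\cB F\|\le P^C\|F\|+\lambda^{-1/4}\|\nabla_KF\| .
\end{equation}
The terms without $W$ are horizontal derivatives of $\tilde\psi$ with coefficients $O(P^C)$. By \eqref{ell} they contribute at most $P^C\|F\|$. For the other terms, it suffices to bound $\|\mathsf J\|_{-1}+\lambda^{-1/2}\|\mathsf J\|_0$ for each of the four Jacobians $\mathsf J$ in \eqref{Q}. By \eqref{Wsize} and \eqref{null},
\[
\lambda|\nabla_K\psi|+|\nabla_a\psi|+|\nabla_K\nabla_h\psi|+|w|+|\nabla_Kw|\le P^C\lambda^{-7/8}.
\]
The identity $J(f,g)=\nabla_{a_h}\cdot(g\nabla_{a_h}^\perp f)$ gives
\[
\|\mathsf J\|_{-1}\le P^C\lambda^{-7/8}\big(\|\tilde\psi\|_1+\|\tilde w\|_0\big)\le P^C\lambda^{-3/8}\|F\| .
\]
The second inequality in \eqref{null} gives
\[
\|\mathsf J\|_0\le P^C\lambda^{-7/8}\big(\|\nabla_K\tilde\psi\|_1+\|\tilde\psi\|_1+\|\nabla_K\tilde w\|_0\big)+P^C\lambda^{1/8}\|\nabla_K\tilde\psi\|_0 .
\]
Here $\|\nabla_K\tilde\psi\|_0\le P^C(\|\nabla_Kq\|_{-2}+\|q\|_{-2})$. Hence $\lambda^{-1/2}\|\mathsf J\|_0\le P^C\lambda^{-3/8}(\|\nabla_KF\|+\|F\|)$, and \eqref{B} follows.

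{\bf Step 3}: The energy inequality.
Let
\[
E=\|A_0^{-1}q\|_0^2+\langle A_0^{-1}\tilde w,\tilde w\rangle+\lambda^{-1}\big(\langle A_0^{-1}q,q\rangle+\|\tilde w\|_0^2\big).
\]
Then $P^{-C}\|F\|^2\le E\le P^C\|F\|^2$, and the operator $F\mapsto\partial_z^0(\tilde w,A_0^{-1}q)$ is skew-symmetric for this Hermitian form. The time dependence of $A_0$ contributes at most $P^CE$ to $dE/dt$. The field $\partial_z-\partial_z^0$ is horizontal, so $\|(\partial_z-\partial_z^0)(\tilde w,A^{-1}q)\|\le P^C\|F\|$. It remains to bound $\partial_z^0(A^{-1}-A_0^{-1})q$. Put
\[
\partial_*=\partial_{a_3}-k_3|k_h|^{-2}\,k_h\cdot\nabla_{a_h}.
\]
This field annihilates $K\cdot a$, so $|\partial_*g|\le P^C|\nabla_Kg|$. The field $\partial_z^0-\partial_*$ is horizontal, with coefficients $O(P^C)$. Commuting $\partial_*$ with $A^{-1}-A_0^{-1}$ and using \eqref{ell}, we find
\[
\|(0,\partial_z^0(A^{-1}-A_0^{-1})q)\|\le P^C\|F\|+P^C\rho\big(\|\partial_*q\|_{-3}+\lambda^{-1/2}\|\partial_*q\|_{-2}\big).
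\]
Since $\|\partial_*q\|_{-2}\le P^C\|\nabla_KF\|$, integration of the inequality for $E^{1/2}$ yields
\begin{equation}\label{energy}
\|F(t)\|\le P^C\int_0^t\Big(\|F\|+\lambda^{-1/4}\|\nabla_KF\|+\rho\|\partial_*q\|_{-3}+\|f\|\Big)\,ds .
\end{equation}

{\bf Step 4}: The low horizontal modes.
The term $\rho\|\partial_*q\|_{-3}$ is too large to be absorbed directly by the shrinking of the tube. It is small on high horizontal modes, and we treat the low ones in Eulerian variables. Let $R\ge P$ be a fixed power of $P$, to be chosen; the constants $C$ in this step and the next do not depend on that power. For $n\in\nZ^2$ with $0<|n|\le R$, set
\[
e_n=e^{-in\cdot X_h},\qquad c_n(t,a)=\int_{\nT^2}(Fe_n)(t,a_h+a',a_3)\,da' .
\]
These functions are holomorphic in $a$, and $\nabla_{a_h}c_n=0$. Since $RP^C\rho\le1$, the function $e_n$ and the derivatives of it that occur below are bounded by $R^C$. They differ from their values on the real torus by at most $R^C\rho$.

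We expand $\partial_*q$, as a function on $\nT^3$, in the orthogonal system formed by the restrictions of the $e_n$ to the real torus. The modes $|n|>R$ contribute at most $P^CR^{-1}\|\partial_*q\|_{-2}$ to $\|\partial_*q\|_{-3}$. In the remaining coefficients we replace $e_n(a)$ by $e_n(a+i\eta)$, and we use $\int(\partial_*F)e_n=\partial_*c_n-\int F\partial_*e_n$. This gives
\begin{equation}\label{low}
\|\partial_*q\|_{-3}\le\big(P^CR^{-1}+R^C\rho\big)\|\nabla_KF\|+R^C\|F\|+P^C\sum_n\|\partial_*c_n\|_0 .
\end{equation}
We have $\partial_ze_n=0$ and $Ae_n=(\kappa+|n|^2)e_n$, also for complex $a$. Thus $c_n=(c_n^1,c_n^2)$ satisfies
\[
\partial_tc_n+\vartheta\,\partial_{a_3}\Big(c_n^2,\frac{c_n^1}{\kappa+|n|^2}\Big)=\int_{\nT^2}\big(F\partial_te_n+(f-\vartheta\cB F)e_n\big)\,da' .
\]
The left side has constant coefficients, and it conserves $\|c_n^1\|_0^2+(\kappa+|n|^2)\|c_n^2\|_0^2$. By \eqref{B},
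\begin{equation}\label{cn}
\sum_n\|c_n(t)\|_0\le R^C\int_0^t\Big(\|F\|+\lambda^{-1/4}\|\nabla_KF\|+\|f\|\Big)\,ds .
\end{equation}

{\bf Step 5}: The a priori estimate.
For $M\ge1$ and $j=1,2$, let
\[
[F]_j=\sup_{t,\eta}\ e^{-Mt}d(t,\eta)^j\|F(t)\|,
\]
and define $[c_n]_j$ in the same way with $\|\cdot\|_0$. The norms are invariant under real translations. Hence Cauchy's formula gives $[\nabla_KF]_2\le C[F]_1$ and $[\partial_*c_n]_2\le P^C[c_n]_1$. Since $\partial_td=-\rho/P$,
\[
\Big[\int_0^tF\Big]_1\le M^{-1}[F]_1,\qquad \Big[\int_0^tF\Big]_1\le P\rho^{-1}[F]_2 ,
\]
and the same bounds hold with the norm inside the integral. Assume that $[F]_1<\infty$. Then \eqref{energy}, \eqref{low} and \eqref{cn} imply
\begin{align*}
[F]_1&\le\Big(\frac{P^C}{R}+R^C\Big(\frac1M+\rho+\frac{\lambda^{-1/4}}\rho\Big)\Big)[F]_1+P^C\sum_n[c_n]_1+\frac{P^C}\rho[f]_2,\\
\sum_n[c_n]_1&\le R^C\Big(\frac1M+\frac{\lambda^{-1/4}}\rho\Big)[F]_1+\frac{R^C}\rho[f]_2 .
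\end{align*}
We choose first $R$ and then $M$ as sufficiently large fixed powers of $P$. Because $r\le\rho\le1/N$, all terms with $[F]_1$ on the right can be absorbed. We obtain
\begin{equation}\label{apriori}
[F]_1\le\lambda[f]_2 .
\end{equation}

{\bf Step 6}: Existence.
Let $\mathcal Y$ be the Banach space of analytic pairs on $\cD_\rho(\sigma)$ with zero horizontal average and finite norm $[\cdot]_2$. By \eqref{null}, \eqref{ell} and \eqref{B}, $[\cG F]_2\le\lambda^C[F]_1$. So $\cG\int_0^t$ is bounded on $\mathcal Y$. Estimate \eqref{apriori} and the identity $\partial_tF=f-\vartheta\cG F$ show that the operators $I+\vartheta\cG\int_0^t$ are bounded below, uniformly in $\vartheta\in[0,1]$. For $\vartheta=0$ the operator is the identity. By the method of continuity it is invertible for $\vartheta=1$, and this solves \eqref{lin}.

Finally, $[f]_2\le C\sup|f|$. By \eqref{ell}, Cauchy's formula and Sobolev's embedding, $|\tilde W|\le(\lambda/\delta)^{C_0}e^{MP}[F]_1$ on $\cD_\rho(\sigma-\delta)$, with an absolute $C_0$. Now \eqref{linest} follows from \eqref{apriori} and \eqref{scales2}.
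\end{proof}

\section{Existence of Oscillating Solutions}

We now turn solutions of the amplitude system into exact solutions of \eqref{HM}.

\begin{definition}\label{wave}
Let a $P$-frame and an admissible $k$ be given, and let $p(t)$ be a real solution of \eqref{amp} at $a=0$. A \emph{wave with amplitude $p$} is a solution $W=(\psi,w)$ of \eqref{pert} that is analytic on $[0,T]\times\cT(1/N)$ and satisfies there
\begin{equation}\label{W1}
\lambda^2|\psi|+\lambda|w|\le B .
\end{equation}
We also require that, for real $a$ with $|a|_K\le\lambda^{-1/2}$,
\begin{equation}\label{W2}
\Big|\nabla_a\nabla_{a_h}\psi-\frac{Gp_1(t)}{|\xi_h(t,0)|^2}\,k\otimes k_h\Big|+\big|\nabla_{a_h}w-Gp_2(t)k_h\big|\le\lambda^{-1/4}.
\end{equation}
\end{definition}

By \eqref{W1} and Lemma \ref{tube}, the velocity $(\nabla_h^\perp\psi,w)$ of a wave is $O(B^C/\lambda)$, and its gradient is $O(B^C)$. Therefore, in Eulerian variables,
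\begin{equation}\label{holder}
\|(\nabla_h^\perp\psi,w)(t)\|_{C^\gamma}\le B^C\lambda^{\gamma-1},\qquad 0<\gamma<1 .
\end{equation}
At $a=0$, \eqref{W2} gives
\begin{equation}\label{center}
\Delta_h\psi=Gp_1+O(1),\qquad \nabla_hw=Gp_2\,\xi_h+O(1).
\end{equation}

The expansion will be carried out on a decreasing family of relatively open sets $\Omega_\sigma\subset[0,T]\times(\nC^3/2\pi\nZ^3)$, $0\le\sigma\le1$, with connected time slices. We make three hypotheses.
\begin{enumerate}
\item[(H1)] $\Omega_1\supset[0,T]\times\cS(1/P)$. If $(t,a)\in\Omega_{\sigma+\delta}$, $0\le s\le t$ and $|a'-a|\le\delta/P$, then $(s,a')\in\Omega_\sigma$. The functions $X-a$, $U\circ X$ and $|\xi_h|^{-2}$ are analytic and bounded by $P$ on $\Omega_0$.
\item[(H2)] If $f$ is bounded and analytic on $\Omega_\sigma$, and has zero horizontal average on the real torus, then $\cL\bar W=f$ has an analytic solution with zero horizontal average, such that
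\[
\sup_{\Omega_{\sigma+\delta}}|\bar W|\le(P/\delta)^{C_0}\sup_{\Omega_\sigma}|f| .
\]
\item[(H3)] There is a weight $\varpi:\Omega_0\to(0,P]$ such that $\varpi(t,a)\le P\varpi(t,a')$ for $|a-a'|\le1/P$, and
\[
|\Psi(t,s,a)|\le P\,\varpi(t,a)/\varpi(s,a),\qquad s\le t .
\]
There is an analytic solution $p(t,a)$ of \eqref{amp} on $\Omega_0$ with $|p|\le P\varpi$.
\end{enumerate}

\begin{theorem}\label{WKB}
Under (H1)--(H3) there is a wave $W$ with amplitude $p(t,0)$. For every $m$, if $P\ge P(m)$, then for real $a$
\begin{equation}\label{Cm}
|\nabla^\alpha W(t,a)|\le\lambda^{m+1}\varpi(t,a)+\lambda^{-1},\qquad|\alpha|\le m .
\end{equation}
If $X-a$, $U\circ X$ and $p$ are independent of $a_2$, it suffices to assume (H2) for functions $f$ independent of $a_2$, with $\bar W$ independent of $a_2$.
\end{theorem}

\begin{proof}
{\bf Step 1}: The profile equations.
We look for
\[
\psi=\lambda^{-2}(\psi^*+\bar\psi),\qquad w=\lambda^{-1}w^*+\lambda^{-2}\bar w .
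\]
Here $\bar W=(\bar\psi,\bar w)$ depends on $(t,a)$. The profiles $\psi^*,w^*$ depend also on an angle $\theta$, have zero average in $\theta$, and are evaluated at $\theta=K\cdot a$. We denote the average in $\theta$ by $\langle\cdot\rangle$, and write $g^*=g-\langle g\rangle$. On profiles, $\nabla$ acts as $\nabla+\lambda\xi\partial_\theta$, and the Jacobian acts as $\lambda\{\cdot,\cdot\}$, where
\[
\{f,g\}=\partial_\theta f\ \xi_h\times\nabla_hg-\partial_\theta g\ \xi_h\times\nabla_hf+\lambda^{-1}J(f,g).
\]
The oscillating part of $-A\psi$ is
\begin{equation}\label{pa}
Q^*=|\xi_h|^2\partial_\theta^2\psi^*+\lambda^{-1}(2\xi_h\cdot\nabla_h+\nabla_h\cdot\xi_h)\partial_\theta\psi^*-\lambda^{-2}A\psi^* .
\end{equation}
The oscillating part of \eqref{pert} is
\begin{equation}\label{pb}
\partial_tQ^*-\xi_3\partial_\theta w^*=\lambda^{-1}R_1,\qquad \partial_tw^*+\beta\partial_\theta\psi^*=-\lambda^{-1}R_2,
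\end{equation}
where
\begin{align*}
R_1&=\partial_zw^*+\{\psi^*,A\phi\}-v_d(\xi_2\partial_\theta+\lambda^{-1}\partial_y)\psi^*+\{\psi^*+\bar\psi,\,-Q^*+\lambda^{-2}A\bar\psi\}^*,\\
R_2&=\partial_z\psi^*+J(\psi^*,v)+\{\psi^*+\bar\psi,\,w^*+\lambda^{-1}\bar w\}^* .
\end{align*}
Every nonzero term of $R_1$ and $R_2$ contains an oscillating factor. To compute the averaged part, we use \eqref{Q} and $J(f,g)=\nabla_h\cdot(g\nabla_h^\perp f)$. With $\mathbf g=(\xi_h\partial_\theta+\lambda^{-1}\nabla_h)\psi^*$, the result is
\begin{equation}\label{pc}
\cL\bar W=\Big(\nabla_h\cdot\nabla_h\cdot\langle\mathbf g^\perp\otimes\mathbf g\rangle,\ -\nabla_h\cdot\langle w^*\mathbf g^\perp\rangle\Big)-\lambda^{-2}\cQ(\bar W,\bar W).
\end{equation}
The right side is a horizontal divergence, and it contains no positive power of $\lambda$.

{\bf Step 2}: The expansion.
We expand $\psi^*,Q^*,w^*,\bar W$ in powers $\lambda^{-j}$, $j\ge0$, starting with
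\begin{equation}\label{lead}
Q_0^*=Gp_1\cos\theta,\qquad w_0^*=Gp_2\sin\theta,\qquad \psi_0^*=-Gp_1|\xi_h|^{-2}\cos\theta .
\end{equation}
These solve \eqref{pa} and \eqref{pb} at order zero. At order $j\ge1$, \eqref{pa} expresses $\psi_j^*$ through $Q_j^*$ and earlier terms. Then \eqref{pb} becomes
\[
(\partial_t-\cA)(Q_j^*,\partial_\theta w_j^*)=\text{terms determined at orders less than }j,
\]
which we solve with zero initial data. For each $j\ge0$, once the oscillating terms of order $j$ are known, we obtain $\bar W_j$ from \eqref{pc} and (H2). By induction, the profiles of order $j$ are trigonometric polynomials in $\theta$ of degree at most $j+1$. Independence of $a_2$, when it is assumed, is preserved.

We stop at $j=G$. Let $\delta=1/(10G)$. For real $\theta$, put
\[
x_j=\sup_{\Omega_{(3j+2)\delta}}\frac{|\psi_j^*|+|\partial_t\psi_j^*|+|Q_j^*|+|w_j^*|}{\varpi},\qquad \bar x_j=\sup_{\Omega_{(3j+4)\delta}}|\bar W_j| ,
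\]
with the supremum taken also over $\theta$. Each order uses a bounded number of operations of the following kinds: multiplication by a coefficient, differentiation or integration in $\theta$, summation of $O(G)$ terms, Cauchy's estimate with a loss $\delta$ in the domain, Duhamel's formula for \eqref{amp}, and (H2). By (H1)--(H3), each costs a factor at most $G^C$. Cauchy's estimate and Duhamel's formula preserve the weight $\varpi$, and any extra factor $\varpi$ is at most $P$. The bound for $\partial_t\psi_j^*$ follows by differentiating \eqref{pa} in time and using \eqref{pb}. Hence, with $\Lambda=G^C$ independent of $j$, we have $x_0\le\Lambda$ and
\[
x_j\le\Lambda\max_{i+l<j}x_i(1+x_l+\bar x_l),\qquad
\bar x_j\le\Lambda\Big(\max_{i+l\le j}x_ix_l+\max_{i+l\le j-2}\bar x_i\bar x_l\Big).
\]
It follows by induction that
\begin{equation}\label{coef}
x_j\le\Lambda^{6j+1},\qquad\bar x_j\le\Lambda^{6j+4},\qquad0\le j\le G .
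\end{equation}

Let $W^{\rm app}$ be given by the truncated sums, with $\theta=K\cdot a$. On $\cT(8/N)$ we have $|\im\theta|\le1$, so a trigonometric polynomial of degree $j$ is at most $e^j$ times its maximum over real $\theta$. By \eqref{coef}, on this tube,
\begin{equation}\label{app}
\psi^{\rm app}=\lambda^{-2}(\psi_0^*+\bar\psi_0)+O(G^C\lambda^{-3}),\qquad w^{\rm app}=\lambda^{-1}w_0^*+O(G^C\lambda^{-2}).
\end{equation}
The residual $\cE(W^{\rm app})$ contains only powers $\lambda^{-j}$ with $G<j\le2G+C$. Their coefficients are linear or quadratic in the terms just constructed. The only time derivatives in them are $\partial_t\psi_{G-1}^*$ and $\partial_t\psi_G^*$, which come from truncating \eqref{pa}. Thus
\[
|\cE(W^{\rm app})|\le\Lambda^C\sum_{j>G}(e\Lambda^6/\lambda)^j\le\tfrac12e^{-G}\qquad\text{on }\cT(8/N).
\]

The horizontal average of $W^{\rm app}$ is at most $e^{-G}$ on $\cT(8/N)$. Indeed, it comes from terms $g(t,a)e^{inK\cdot a}$ with $n\ne0$ and $g$ holomorphic on $\cS(1/P)$. Shifting $a_h$ by $i\operatorname{sgn}(n)k_h/(2P|k_h|)$ gains the factor $e^{-|n|\lambda/(2P^2)}$. Let $W^{(0)}$ be $W^{\rm app}$ minus its horizontal average. This subtraction only removes the horizontal average of the residual, so $|\cE(W^{(0)})|\le e^{-G}$.

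{\bf Step 3}: The exact solution.
We use Newton's method. Let $\rho=1/N$, $\sigma_0=4\rho$, $\delta_i=2^{-i-1}\rho$ and $\sigma_{i+1}=\sigma_i-2\delta_i$. Let $\epsilon_i$ be the supremum of $|\cE(W^{(i)})|$ on $\cD_\rho(\sigma_i)$. We define $W^{(i+1)}=W^{(i)}+\tilde W^{(i)}$, where $\tilde W^{(i)}$ solves \eqref{lin} with $W=W^{(i)}$ and $f=-\cE(W^{(i)})$. Then $\cE(W^{(i+1)})=\cQ(\tilde W^{(i)},\tilde W^{(i)})$.

Suppose that $W^{(i)}$ satisfies \eqref{Wsize}. By Theorem \ref{linear} and Lemma \ref{tube}, $\tilde W^{(i)}$ and its spatial derivatives up to order three are at most $e^N(2^i\lambda)^C\epsilon_i$ on $\cD_\rho(\sigma_{i+1})$. Hence
\[
\epsilon_{i+1}\le e^{2N}(2^i\lambda)^C\epsilon_i^2 .
\]
For $W^{(0)}$, the left side of \eqref{Wsize} is at most $G^C$. Since $G$ is much larger than $N+\log\lambda$, induction shows that $\epsilon_i\le\exp(-(3/2)^iG)$, and that \eqref{Wsize} holds for all $i$. The iterates converge on $\cD_\rho(2\rho)\supset[0,T]\times\cT(1/N)$. Passing to the limit in the time-integrated equation gives a solution $W$ of \eqref{pert}. It is smooth in time by the equation, and
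\begin{equation}\label{corr}
|W-W^{\rm app}|\le e^{-G/2}\qquad\text{on }\cT(1/N).
\end{equation}

Now \eqref{W1} follows from \eqref{app} and \eqref{corr}. To get \eqref{W2}, we differentiate these formulas using Lemma \ref{tube}. The terms in which all derivatives fall on the angle in \eqref{lead} give the main terms of \eqref{W2}, up to $O(G^C\lambda^{-1/2})$ when $|a|_K\le\lambda^{-1/2}$. The other terms are $O(G^C\lambda^{-1})$.

For \eqref{Cm}, we apply Cauchy's estimate to \eqref{coef} in $\cS(1/P)$, and to \eqref{corr} in $\cT(1/N)$. The oscillating terms contribute at most $G^{C_m}\lambda^{m-1}\varpi$, the averaged terms $G^{C_m}\lambda^{-2}$, and the correction $\lambda^{C_m}e^{-G/2}$. This completes the proof.
\end{proof}

\section{Finite-Time Blow-up}

The following property will be passed from each wave to the next. It says that the amplitude of $\nabla_hv$ reaches a nondegenerate record value, at a time when the amplitude of the vorticity vanishes.

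\begin{definition}\label{peak}
A solution $p$ of \eqref{amp} at $a=0$ \emph{peaks at} $t_1\in[1/P,T-1/P]$ if $|p|\le P$ on $[0,T]$ and
\[
p(t_1)=(0,1),\qquad\beta\xi_3(t_1,0)\ge\frac1P,\qquad 1-p_2(t)\ge\frac{(t_1-t)^2}P\quad\text{for }0\le t\le t_1 .
\]
\end{definition}

In the next three statements we fix a $P$-frame $(U,X,T)$, an admissible $k$, and a wave $W$ whose amplitude $p$ peaks at $t_1$. We write $\xi(t)$ and $\beta$ for the values at $a=0$, and set
\begin{equation}\label{tau}
\mu=\xi_3(t_1),\qquad\Xi=|\xi_h(t_1)|,\qquad\tau=\Big(\frac{2\ell}{G|\mu|}\Big)^{1/2},\qquad T^+=t_1+4\tau .
\end{equation}
The numbers $|\mu|$, $|\beta|$ and $|\xi_h(t)|$ lie in $[P^{-C},P^C]$. In particular $4\tau\le1/P$, so $T^+\le T$. From \eqref{amp} we get $|1-p_2(t)|\le P^C(t-t_1)^2$ on $[0,T]$. For $t=t_1+\tau s$ with $|s|\le4$, we get
\begin{equation}\label{taylor}
p_1=\mu\tau s+O(P^C\tau^2),\qquad1-p_2=\frac{\beta\mu}{2\Xi^2}\tau^2s^2+O(P^C\tau^3).
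\end{equation}

The new solution is $U^+=U+W$. We denote its particle labels by $b$, and define
\[
\partial_tY=(\nabla_{a_h}^\perp\psi(t,Y),0),\qquad Y(t_1,b)=b,\qquad X^+(t,b)=X(t,Y(t,b)).
\]
Since $X$ preserves horizontal area, $X^+$ is a flow of $U^+$. Objects attached to $(U^+,X^+)$ and a vector $k^+$ carry the superscript $+$. The norm $|\cdot|_K$ and the sets $\cT$ and $\cD_\rho$ still refer to the old $K$ and $P$.

\begin{lemma}\label{flow}
On $\cT(1/(2N))$, the vector field that defines $Y$ has $|\cdot|_K$-norm at most $B^C/\lambda$. On $\cT(1/(8N))$, the maps $Y(t,\cdot)$ and their inverses are holomorphic, move points by at most $B^C/\lambda$ in the norm $|\cdot|_K$, and have Jacobian matrices bounded by $B^C$. The triple $(U^+,X^+,T^+)$ is a $P^+$-frame.

Suppose that $|k^+|\le G$ and $|k_h^+|\ge1/G$, and regard $\xi^+$ and $\cA^+$ as functions of $(t,a)$, where $a=Y(t,b)$. Then $|\xi_h^+|^{-2}$, $\cA^+$ and $\nabla_K\cA^+$ are analytic and bounded by $B^C$ on $\cT(4r)$.
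\end{lemma}
\begin{proof}
By Lemma \ref{tube}, both $\nabla_{a_h}^\perp\psi$ and $K_h\cdot\nabla_{a_h}^\perp\psi=J(\psi,K\cdot a)$ are bounded by $CP\lambda|\nabla_K\psi|$. By \eqref{W1}, this is at most $B^C/\lambda$ on $\cT(1/(2N))$. So complex trajectories that meet $\cT(1/(4N))$ exist on $[0,T]$ and move by at most $B^C/\lambda$. Lemma \ref{tube}, applied to the displacements, bounds the Jacobian matrices. It follows that $Y(t,\cdot)$ maps $\cS(1/P^+)$ into $\cT(r)$, and so we have a $P^+$-frame.

The functions $\xi^+=\nabla(k^+\cdot Y^{-1})$ and $\beta^+$ are bounded by $B^C$ on $\cT(1/(8N))$. At real points, $|k_h^+|\le|\partial X^+/\partial b|\,|\xi_h^+|$, so $|\xi_h^+|\ge B^{-C}$. By Cauchy's estimate, a lower bound of this form for the modulus of $|\xi_h^+|^2$ persists on a tube of radius $B^{-C}>8r$. A second use of Cauchy's estimate on that tube completes the proof.
\end{proof}

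\begin{proposition}\label{ODE}
There is a vector $k^+$, admissible for $P^+$, with $|k^+|\le G$ and $|k_h^+|\ge1/G$, for which the following holds. The new amplitude system at $b=0$ has a solution $p^+$ that peaks, relative to $P^+$ and $T^+$, at a time $t_1^+\in[t_1+\tau,t_1+3\tau]$. Moreover, there is a function $g>0$ on $[0,T^+]$ such that
\begin{gather}
|\Psi^+(t,s,0)|\le G^Cg(t)/g(s)\quad(s\le t),\qquad|p^+(0)|\le g(0),\label{g1}\\
g\le e^{P^C}\ \text{ on }[0,T^+],\qquad g\le e^{-\sqrt\ell/2}\ \text{ on }[0,t_1-\tau/2].\label{g2}
\end{gather}
\end{proposition}

\begin{proof}
{\bf Step 1}: The new wave vector.
Let $\xi^\circ(t)=(\partial X/\partial a)^{-T}(t,0)\,k^+$. We choose $k^+\in\nZ^3/\lambda^+$ within $C/\lambda^+$ of the vector for which
\[
\xi^\circ(t_1)=\big(\xi_h(t_1)^\perp,\ |\mu|\ell\big).
\]
Then $P^{-C}\le|k_h^+|\le P^C$ and $|k^+|\le P^C\ell$. Consequently $|\xi_h^\circ|\le P^C$ and $|\xi^\circ|+|\partial_t\xi^\circ|\le P^C\ell$ on $[0,T]$. Since $X$ preserves horizontal area, $k_h\times k_h^+=\Xi^2+O(P/\lambda^+)$.

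Let $\zeta(t)$ be the value of $\nabla_a(k^+\cdot Y^{-1})$ at $a=Y(t,0)$. By Lemma \ref{flow}, \eqref{W2} applies at this point. Differentiating the transport equation for $k^+\cdot Y^{-1}$, and using \eqref{amp}, we obtain
\[
\zeta'=\frac G\beta\,p_2'\,(k_h\times\zeta_h)\,k+O(\lambda^{-1/4}|\zeta|),\qquad\zeta(t_1)=k^+ .
\]
Without the error term, $k_h\times\zeta_h$ is constant, the equation is integrated directly, and its solution operator is bounded by $G^2$. By Gronwall's lemma the error term changes $\zeta$ by $O(G^C\lambda^{-1/4})$. Thus, at $b=0$,
\begin{equation}\label{xi}
\xi^+(t)=\xi^\circ(t)-D(t)\xi(t)+O(\lambda^{-1/5}),\qquad D=\frac{G\,\Xi^2}\beta(1-p_2).
\end{equation}
By Lemma \ref{beta} we may compute $\beta^+$ at $t_1$. There $\nabla_h(v+w)=G\xi_h+O(P^C)$ by \eqref{center}, so
\begin{equation}\label{betaplus}
\beta^+=-G\,\Xi^2+O(P^C\ell).
\end{equation}

{\bf Step 2}: Early times.
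Let $t_0=t_1-\tau/2$, $t\le t_0$ and $\sigma=t_1-t$. By Definition \ref{peak}, $P^{-C}G\sigma^2\le|D|\le P^CG\sigma^2$. Also $G\sigma^2\ge P^{-C}\ell$. Hence $D\xi_h$ dominates $\xi_h^\circ$ in \eqref{xi}, and
\[
|\xi_3^+|\le P^CG\sigma^2,\qquad\frac{|\beta^+|}{|\xi_h^+|^2}\le\frac{P^C}{G\sigma^4}.
\]
In the variables $(p_1^+/(G\sigma^3),p_2^+)$, the matrix of the amplitude system therefore has norm at most $M_0/\sigma$, where $M_0=P^C$. Put $g_0(t)=(\tau/(2\sigma))^{M_0}$. Since $G^{-1}\le G\sigma^3\le G^2$,
\begin{equation}\label{early}
|\Psi^+(t,s,0)|+|\Psi^+(s,t,0)|\le G^Cg_0(t)/g_0(s),\qquad0\le s\le t\le t_0 .
\end{equation}
Here $e^{-P^C}\le g_0\le1=g_0(t_0)$, because $\log G\le P$.

{\bf Step 3}: Amplification.
Let $t=t_1+\tau s$, with $-1/2\le s\le4$. By \eqref{taylor}, $D=\operatorname{sgn}(\mu)\ell s^2+O(G^{-1/3})$. We write solutions of the amplitude system as $(\tau|\mu|\ell Z_1,Z_2)$. Then \eqref{tau}, \eqref{xi} and \eqref{betaplus} give
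\begin{equation}\label{model}
\frac{dZ_1}{ds}=\alpha_1Z_2,\quad\frac{dZ_2}{ds}=\alpha_2Z_1,\qquad
\alpha_1=1-s^2+O(G^{-1/4}),\quad\alpha_2=\frac{2+O(G^{-1/4})}{\ell^{-2}+s^4}.
\end{equation}
Take $Z(-1/2)=(1,1)$. For $|s|\le1/2$ we have $1/2\le\alpha_1\le2$ and $16\le\alpha_2\le3\ell^2$. So both components increase. The ratio $h=Z_1/Z_2$ solves $h'=\alpha_1-\alpha_2h^2$, and therefore stays in $[1/(3\ell),1]$. On this interval, the solution matrix from $s'$ to $s\ge s'$ has nonnegative entries and maps $Z(s')$ to $Z(s)$. Its entries are thus at most
\begin{equation}\label{mid}
3\ell\,Z_2(s)/Z_2(s').
\end{equation}
For $|s|\le\ell^{-1/2}$ we have $\alpha_2\ge\ell^2/2$, and so $(Z_1Z_2)'\ge2\sqrt{\alpha_1\alpha_2}\,Z_1Z_2\ge\ell Z_1Z_2$. We conclude that
\[
\bar Z:=Z_2(1/2)\ge e^{\sqrt\ell}.
\]

{\bf Step 4}: The new peak.
On $[1/2,4]$ we have $|\alpha_1|\le C$ and $c\le\alpha_2\le C$. The solution matrices of \eqref{model} are bounded there, and $|Z|\le C\bar Z$. While $Z_1>0$, the component $Z_2$ increases and $h'\le\alpha_1$. Since $h(1/2)\le1$ and $\int_{1/2}^3(1-s^2)\,ds<-6$, the component $Z_1$ has a first zero $s_*<3$.

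On $[1/2,3/4]$ we have $\alpha_1\ge1/4$, so $s_*>3/4$ and $Z_1(3/4)\ge\bar Z/16$. For $3/4\le s\le\min(s_*,1+c_1)$ we have $Z_1'\ge-C(c_1+G^{-1/4})\bar Z$. Hence $s_*\ge1+c_1$ for a small constant $c_1>0$. On $[s_*-c_1/2,s_*]$ it follows that $\alpha_1\le-c$, and so $Z_1\ge c\bar Z(s_*-s)$. We integrate the equation for $Z_2$ on this interval, and use the monotonicity of $Z_2$ before it. This gives
\begin{equation}\label{record}
1-Z_2(s)/Z_2(s_*)\ge c(s_*-s)^2,\qquad-1/2\le s\le s_* .
\end{equation}

Let $t_1^+=t_1+\tau s_*$ and $p^+=(\tau|\mu|\ell Z_1,Z_2)/Z_2(s_*)$, extended to $[0,T^+]$ by the equation. Since $G^{-1}\le\tau|\mu|\ell\le1$, we have $|p^+|\le C$ on $[t_0,T^+]$. By \eqref{early}, there is $M_1=e^{P^C}$ such that $|p^+|\le M_1/\bar Z\le1/2$ on $[0,t_0]$. Also $\beta^+\xi_3^+(t_1^+)\ge cG\,\Xi^2|\mu|\ell\ge1$, since both factors are negative. Together with \eqref{record}, these facts show that $p^+$ peaks at $t_1^+$.

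Extend $g_0$ by $Z_2(s)$ for $|s|\le1/2$, and by $\bar Z$ for $s\ge1/2$. Set $g=M_1g_0/(g_0(0)\bar Z)$. Then \eqref{g1} follows from \eqref{early}, \eqref{mid} and the bound on $[1/2,4]$. Finally, \eqref{g2} follows from $M_1/g_0(0)\le e^{P^C}$ and $\bar Z\ge e^{\sqrt\ell}$.
\end{proof}

\begin{proposition}\label{step}
The $P^+$-frame $(U^+,X^+,T^+)$ carries a wave $W^+$ with amplitude $p^+$. For every $m$, if $P\ge P(m)$, then
\begin{equation}\label{small}
|\nabla^\alpha W^+(t,\bx)|\le2/\lambda^+,\qquad|\alpha|\le m,
\end{equation}
whenever $t\le t_1-\tau/2$ or $\operatorname{dist}(\bx,X^+(t,0))\ge1/P$.
\end{proposition}

\begin{proof}
We verify (H1)--(H3) with $P^+$ in place of $P$. Let $\Omega_\sigma$ be the image of $\cD_r((4-\sigma)r)\cap\{t\le T^+\}$ under $(t,a)\mapsto(t,Y^{-1}(t,a))$.

By Lemma \ref{flow}, the trajectories of $Y$ have speed less than $r/P$ in the norm $|\cdot|_K$. Therefore they stay in $\cD_r((4-\sigma)r)$ when followed backward in time. A change of $b$ by $\delta/P^+$ changes $Y$ by at most $\lambda^2\delta/P^+\le r\delta$ in the same norm. With the bounds of Lemma \ref{flow}, this proves (H1).

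The operator $\cL^+$ is the linearization of \eqref{HM} at $U+W$. In the variables $(t,a)$ it is $\cL+2\cQ(W,\cdot)$. Zero horizontal average means the same in $a$ and in $b$ on the real torus, and it extends to the tubes by analytic continuation. Condition \eqref{Wsize} holds on $\cD_r(4r)$ by \eqref{W1} and Cauchy's estimate. So Theorem \ref{linear}, with $\rho=r$, gives (H2) with the constant $e^N(r\delta)^{-C_0}\le(P^+/\delta)^{C_0}$.

For (H3), set
\[
d(b)=\min_{n\in\nZ^3}|\re b-2\pi n|_K,\qquad\varpi(t,b)=g(t)\exp\Big(-\Big(2-\frac tP\Big)\frac{d(b)}r\Big).
\]
Then $\varpi\le P^+$, and $\varpi$ changes by a bounded factor when $b$ changes by $1/P^+$. On $\Omega_0$ we have $|\im b|_K\le5r$. By Lemma \ref{flow}, the matrices $\cA^+$ along the trajectories with labels $b$ and $0$ differ by at most $B^C(d(b)+r)$. Duhamel's formula, \eqref{g1} and Gronwall's lemma give
\[
|\Psi^+(t,s,b)|\le G^C\frac{g(t)}{g(s)}\,e^{B^C(d(b)+r)(t-s)}\le2G^C\frac{\varpi(t,b)}{\varpi(s,b)},
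\]
because $B^CPr\le1/2$. Next, let $\chi$ be the periodization of $\exp(-r^{-2}(b\cdot b+(K\cdot b)^2))$, divided by its value at $b=0$. On $\Omega_0$,
\[
|\chi(b)|\le Ce^{-d(b)^2/(4r^2)}\le Ce^{-2d(b)/r}.
\]
So $p^+(t,b)=\chi(b)\Psi^+(t,0,b)p^+(0)$ satisfies $|p^+|\le P^+\varpi$, and it equals $p^+(t)$ at $b=0$. This proves (H3), and Theorem \ref{WKB} provides $W^+$.

If $t\le t_1-\tau/2$, then $\varpi\le e^{-\sqrt\ell/2}$ by \eqref{g2}. If $X^+(t,b)$ is at distance at least $1/P$ from $X^+(t,0)$, then $d(b)\ge B^{-C}\ge r^{1/2}$, and the same bound for $\varpi$ holds. By \eqref{scales2}, $(\lambda^+)^{m+2}e^{-\sqrt\ell/2}\le1$ for $P\ge P(m)$. Thus \eqref{small} follows from \eqref{Cm}.
\end{proof}

We can now iterate.

\begin{definition}\label{blow}
A smooth solution $(\phi,v)$ of \eqref{HM} on $[0,T_*)\times\nT^3$, with $0<T_*<\infty$, has a \emph{point singularity} if the following hold.
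\begin{enumerate}
\item[(i)] $\int_0^{T_*}\|\Delta_h\phi(t)\|_{L^\infty}\,dt=\int_0^{T_*}\|\nabla_hv(t)\|_{L^\infty}\,dt=\infty$.
\item[(ii)] $\sup_{t<T_*}\|(\bu,v)(t)\|_{C^\gamma}<\infty$ for every $\gamma\in(0,1)$.
\item[(iii)] There is $\bx_*\in\nT^3$ such that all spatial derivatives of $(\phi,v)$ are bounded, uniformly in $t<T_*$, on each compact subset of $\nT^3\setminus\{\bx_*\}$.
\end{enumerate}
\end{definition}

By (i) and uniqueness, $T_*$ is then the lifespan of the smooth solution with the same initial datum.

\begin{proposition}\label{cascade}
Let $m\ge0$ and $P\ge P(m)$. Suppose that a $P$-frame $(U_0,X_0,T_0)$ carries a wave $W_0$ whose amplitude peaks. Then there is a solution $U$ with a point singularity at a time $T_*\le T_0$, such that
\[
\|U(0)-U_0(0)-W_0(0)\|_{C^m}\le1/P .
\]
\end{proposition}

\begin{proof}
Let $P_0=P$ and $P_{n+1}=P_n^+$. Propositions \ref{ODE} and \ref{step} give $P_n$-frames $(U_n,X_n,T_n)$ and waves $W_n$, with $U_{n+1}=U_n+W_n$. We now write $t_n$ for the peak time of $W_n$, and attach the index $n$ to the quantities in \eqref{scales} and \eqref{tau}. Then
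\[
t_n+\tau_n\le t_{n+1}<T_{n+1}=t_n+4\tau_n\le T_n .
\]
So $\tau_n$ decreases to zero, and $t_n$ and $T_n$ have a common limit $T_*$. The times $t_n-\tau_n/2$ increase to $T_*$.

By \eqref{small}, the series $U=U_0+\sum_nW_n$ converges with all spatial derivatives, uniformly on compact subintervals of $[0,T_*)$. Its sum solves \eqref{HM}, and it is smooth in time by the equation. The bound at $t=0$ also follows from \eqref{small}. Property (ii) follows by summing \eqref{holder}. By Lemma \ref{flow}, $|X_{n+1}(t,0)-X_n(t,0)|\le\lambda_n^{-1/2}$. So the curves $X_n(t,0)$ converge uniformly on $[0,T_*]$ to a continuous curve. Let $\bx_*$ be its endpoint. Then the second case of \eqref{small} gives (iii).

To prove (i), consider $I_n=[t_n-\tau_n,t_n-\tau_n/2]$ for large $n$. On this interval, $\|U-W_n\|_{C^2}\le P_n^C$, by \eqref{small} and the bounds of the frame. By \eqref{center} and \eqref{taylor}, at the point $X_n(t,0)$,
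\[
|\Delta_h\phi|\ge\tfrac14G_n|\mu_n|\tau_n-P_n^C,\qquad|\nabla_hv|\ge\tfrac12G_n\Xi_n-P_n^C .
\]
Therefore
\[
\int_{I_n}\|\Delta_h\phi\|_{L^\infty}\,dt\ge\frac{\ell_n}4-1,\qquad\int_{I_n}\|\nabla_hv\|_{L^\infty}\,dt\ge G_n^{1/2}.
\]
Both lower bounds tend to infinity.
\end{proof}

It remains to produce the first wave. For data that are small in $C^\infty$, we obtain it from a parametric resonance.

\begin{theorem}\label{main}
Let $\kappa\ge0$ and $v_d\in\nR$. Let $\Phi(x)$ and $V(x)$ be smooth periodic functions with zero mean, possibly both zero. For every $m\ge0$ and $\epsilon>0$, there is a smooth solution $(\phi,v)$ of \eqref{HM} that has a point singularity at a finite time and satisfies
\[
\|(\phi,v)(0)-(\Phi,V)\|_{C^m(\nT^3)}<\epsilon .
\]
\end{theorem}

\begin{proof}
{\bf Step 1}: The first frame.
By density we may assume that $\Phi$ and $V$ are trigonometric polynomials. After a translation in $x$, we may assume that $\Phi''(0)=0$. Let $\nu=(1+\kappa)^{-1/2}$, and let $\varepsilon>0$ be small. Then
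\[
U_0=\big(\Phi(x)-\varepsilon\nu\sin\nu t\,\cos(x+z),\ \ V(x)+\varepsilon\cos\nu t\,\sin(x+z)\big)
\]
solves \eqref{HM}, since all terms with a $y$-derivative vanish. A flow of $U_0$ is
\[
X_0(t,a)=\big(a_1,\ a_2+t\Phi'(a_1)-\varepsilon\cos\nu t\,\sin(a_1+a_3),\ a_3\big).
\]
For $k=(0,1,k_3)$, at $a=0$, we have $\xi=(\varepsilon\cos\nu t,1,k_3+\varepsilon\cos\nu t)$ and $\beta=k_3-V'(0)$. Choose $k_3>0$ with $k_3\beta=\nu^2/4$. With $\tilde p_1=\nu p_1/(2k_3)$, system \eqref{amp} becomes
\[
\tilde p_1'=\frac\nu2\Big(1+\frac\varepsilon{k_3}\cos\nu t\Big)p_2,\qquad p_2'=-\frac\nu2\,\frac{\tilde p_1}{1+\varepsilon^2\cos^2\nu t}.
\]
For $\varepsilon=0$ this is a rotation with angular velocity $\nu/2$. Write $\mathsf c=\cos(\nu t/2)$ and $\mathsf s=\sin(\nu t/2)$. By variation of constants, the solution matrix over the period $2\pi/\nu$ is, up to $O(\varepsilon^2)$,
\[
-I-\frac{\nu\varepsilon}{2k_3}\int_0^{2\pi/\nu}\cos\nu t\begin{pmatrix}-\mathsf c\mathsf s&\mathsf c^2\\-\mathsf s^2&\mathsf c\mathsf s\end{pmatrix}dt
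=-I-\frac{\pi\varepsilon}{4k_3}\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
Its determinant is one. So for small $\varepsilon$ its eigenvalues are $-e^{\pm2\pi\gamma_0/\nu}$, with $\gamma_0>0$.

Fix such an $\varepsilon$, so small that $\beta\xi_3>0$ for all $t$ and $\|U_0(0)-(\Phi,V)\|_{C^m}<\epsilon/2$. These properties persist when $k_3$ is moved to a nearby rational number. We then multiply $k$ by a positive integer, which only rescales $p_1$, so that $k\in\nZ^3$. In the rest of this proof, constants may depend on these choices, but not on $P$.

{\bf Step 2}: The first peak.
We have $|\Psi(t,s,0)|\le Ce^{\gamma_0(t-s)}$ for $s\le t$. There is a real solution $p\ne0$ on $\nR$ with $p(t+2\pi/\nu)=-e^{2\pi\gamma_0/\nu}p(t)$. Its component $p_2$ changes sign from one period to the next, and tends to zero as $t\to-\infty$. Pick a zero $t''$ of $p_2$. Let $t'$ be the first point at which $p_2$ attains its positive maximum over $(-\infty,t'']$. Then $p_1(t')=0$, and $p_2''(t')<0$ because $\beta\xi_3>0$. Hence
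\[
1-p_2(t)/p_2(t')\ge c\min\{1,(t-t')^2\},\qquad t\le t' .
\]
The same holds with $t'$ replaced by any point of $t'+(4\pi/\nu)\nZ$. For large $P$, take such a point $t_1$ with $|t_1-(\log P)^8|\le C$. Put $T=t_1+1$, and normalize $p_2(t_1)=1$. Then $(U_0,X_0,T)$ is a $P$-frame, $k$ is admissible, $|p(t)|\le Ce^{\gamma_0(t-t_1)}$, and $p$ peaks at $t_1$.

{\bf Step 3}: The first wave.
We apply the last assertion of Theorem \ref{WKB}, with $\Omega_\sigma=[0,T]\times\cS((2-\sigma)P^{-1/2})$. On $\Omega_0$, $\xi_2$ is a nonzero integer and $|\im\xi_1|\le CTP^{-1/2}$. So (H1) holds, and $|\nabla_a\cA|\le T^C$. On functions independent of $a_2$,
\[
\cL\bar W=\big(\partial_t(\kappa-\partial_{a_1}^2)\bar\psi+\partial_{a_3}\bar w,\ \ \partial_t\bar w+\partial_{a_3}\bar\psi\big).
\]
This system conserves the energy of each Fourier mode. Solving it by Fourier series gives (H2), with the constant $CTP\delta^{-2}\le(P/\delta)^2$.

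Let $d(a)$ be the distance from $\re(a_1,a_3)$ to $2\pi\nZ^2$, and set
\[
\varpi=e^{\gamma_0(t-t_1)}e^{-(2-t/T)P^{1/2}d(a)},\qquad p(t,a)=e^{-P(2-\cos a_1-\cos a_3)}\Psi(t,0,a)p(0).
\]
On $\Omega_0$ we have $|\cA(t,a)-\cA(t,0)|\le T^C(d(a)+P^{-1/2})$, and $T$ is only a power of $\log P$. Gronwall's lemma gives $|\Psi(t,s,a)|\le C\varpi(t,a)/\varpi(s,a)$. The scalar factor in $p(t,a)$ is at most $Ce^{-cPd(a)^2}\le Ce^{-2P^{1/2}d(a)}$. Thus (H3) holds, and we obtain a wave $W_0$ with amplitude $p$. By \eqref{Cm},
\[
\|W_0(0)\|_{C^m}\le C\big(\lambda^{m+1}e^{-\gamma_0t_1}+\lambda^{-1}\big).
\]
This tends to zero as $P\to\infty$, because $\log\lambda\le2(\log P)^7$. Proposition \ref{cascade}, with $P$ large, completes the proof.
\end{proof}

Adding constants to $\phi$ and $v$ preserves \eqref{HM}, so the assumption of zero mean in Theorem \ref{main} is no restriction. If smallness is required only in a H\"older norm, the first wave needs no time to grow, and the background can be arbitrary.

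\begin{theorem}\label{dense}
Let $\kappa\ge0$ and $v_d\in\nR$. Let $(\phi^0,v^0)\in C^\infty(\nT^3)$ have zero horizontal average. For every $\gamma\in(0,1)$ and $\epsilon>0$, there is a smooth solution of \eqref{HM} that has a point singularity at a time $T_*<\epsilon$ and satisfies
\[
\|(\bu,v)(0)-(\nabla_h^\perp\phi^0,v^0)\|_{C^\gamma(\nT^3)}<\epsilon .
\]
\end{theorem}

\begin{proof}
We may assume that $\phi^0$ and $v^0$ are trigonometric polynomials. By \eqref{Q}, the first equation of \eqref{HM} can be written as
\[
\partial_t\bu=\nabla_h^\perp A^{-1}\big(\nabla_h\cdot J(\phi,\nabla_h\phi)+v_d\partial_y\phi-\partial_zv\big)
\]
in Eulerian variables. So the system for $(\bu,v)$ loses one derivative in the algebras with norms $\sum_ne^{\sigma|n|}|\hat f(n)|$. More precisely, on bounded sets its right side is Lipschitz from index $\sigma$ to index $\sigma'<\sigma$, with constant $C/(\sigma-\sigma')$. Under this condition, the abstract Cauchy-Kovalevskaya theorem \cite{Ni} gives a solution $U_0$ on some interval $[0,T]$, $T<\epsilon$, that is analytic in a strip. Let $X_0$ be its flow, with $X_0(0,a)=a$.

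Take $k=(0,1,k_3)$, with an integer $k_3$ so large that $\beta\xi_3>0$ at $t=0$, $a=0$. Let $p(t,a)$ solve \eqref{amp} with $p(T/2,a)=(0,1)$. If $T$ is small enough, then $\beta\xi_3>0$ and $\partial_t^2p_2<0$ on $[0,T]$ at $a=0$. So for every $P\ge P'$, with $P'$ fixed and large, $(U_0,X_0,T)$ is a $P$-frame and $p(\cdot,0)$ peaks at $T/2$.

Let $\Omega_\sigma=\cD_{r'}((4-\sigma)r')$, where the domain and the scale $r'$ are formed with the fixed parameter $P'$. Then (H1) and (H3), with $\varpi=1$, hold for all large $P$. So does (H2), by Theorem \ref{linear} applied with the parameter $P'$ and $W=0$. Theorem \ref{WKB} gives a wave $W_0$. By \eqref{holder}, its velocity tends to zero in $C^\gamma$ as $P\to\infty$. Proposition \ref{cascade}, with $m=2$, completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} L. Alp\"oge and T. Buckmaster, \emph{Blowup for the Boussinesq equations with smooth forcing}, manuscript (2026).
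\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, \emph{Finite-time singularity formation for the three-dimensional Euler equations}, arXiv:2611.26772.
\bibitem{CLS} R. E. Caflisch, M. C. Lombardo and M. Sammartino, \emph{Vortex layers of small thickness}, Comm. Pure Appl. Math. 73 (2020), 2104--2179.
\bibitem{CFT} C. Cao, A. Farhat and E. S. Titi, \emph{Global well-posedness of an inviscid three-dimensional pseudo-Hasegawa-Mima model}, Comm. Math. Phys. 319 (2013), 195--229.
\bibitem{CGT1} C. Cao, Y. Guo and E. S. Titi, \emph{Global strong solutions for the three-dimensional Hasegawa-Mima model with partial dissipation}, J. Math. Phys. 59 (2018), 071503.
\bibitem{CGT2} C. Cao, Y. Guo and E. S. Titi, \emph{Global regularity for a rapidly rotating constrained convection model of tall columnar structure with weak dissipation}, arXiv:1810.03596.
\bibitem{CGT3} C. Cao, Y. Guo and E. S. Titi, \emph{Analysis of a three-dimensional rapidly rotating convection model without thermal diffusion}, arXiv:2507.16143.
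\bibitem{CH} J. Chen and T. Y. Hou, \emph{Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data I: Analysis}, arXiv:2210.07191.
\bibitem{CHX} X. Chen, H. Hou and Xiang, \emph{On finite-time blow-up of the 2D inviscid Boussinesq equations}, preprint (2026), as cited in \cite{DY}.
\bibitem{Ch} C. Cheverry, \emph{Cascade of phases in turbulent flows}, Bull. Soc. Math. France 134 (2006), 33--82.
\bibitem{CKV} P. Constantin, I. Kukavica and V. Vicol, \emph{Contrast between Lagrangian and Eulerian analytic regularity properties of Euler equations}, arXiv:1504.00727.
\bibitem{CM} D. C\'ordoba and L. Mart\'inez-Zoroa, \emph{Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source}, arXiv:2410.22920.
\bibitem{CMZ} D. C\'ordoba, L. Mart\'inez-Zoroa and F. Zheng, \emph{Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\nR^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$}, Ann. PDE 11 (2025), article 19.
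\bibitem{Dai} M. Dai, \emph{Finite-time blowup for 2D unforced IPM}, arXiv:2610.06712.
\bibitem{DY} M. Dai and X. Yang, \emph{Finite-time blowup for 3D ideal magnetohydrodynamics system}, arXiv:2612.33520.
\bibitem{DA} N. D'Angelo, \emph{Kelvin-Helmholtz instability in a fully ionized plasma in a magnetic field}, Phys. Fluids 8 (1965), 1748--1750.
\bibitem{El} T. M. Elgindi, \emph{Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\nR^3$}, Ann. of Math. 194 (2021), 647--727.
\bibitem{EFM} A. Enciso, A. J. Fern\'andez and D. Meyer, \emph{Desingularization of vortex sheets for the 2D Euler equations}, arXiv:2505.18655.
\bibitem{FV} S. Friedlander and M. M. Vishik, \emph{Instability criteria for the flow of an inviscid incompressible fluid}, Phys. Rev. Lett. 66 (1991), 2204--2206.
\bibitem{HM} A. Hasegawa and K. Mima, \emph{Pseudo-three-dimensional turbulence in magnetized nonuniform plasma}, Phys. Fluids 21 (1978), 87--92.
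\bibitem{JKMW} K. Julien, E. Knobloch, R. Milliff and J. Werne, \emph{Generalized quasi-geostrophy for spatially anisotropic rotationally constrained flows}, J. Fluid Mech. 555 (2006), 233--274.
\bibitem{LH} A. Lifschitz and E. Hameiri, \emph{Local stability conditions in fluid dynamics}, Phys. Fluids A 3 (1991), 2644--2651.
\bibitem{MH} J. D. Meiss and W. Horton, \emph{Solitary drift waves in the presence of magnetic shear}, Phys. Fluids 26 (1983), 990--997.
\bibitem{Ni} T. Nishida, \emph{A note on a theorem of Nirenberg}, J. Differential Geom. 12 (1977), 629--633.
\bibitem{OAI} OpenAI, \emph{Finite time blowup for the Euler equation}, preprint (2026).
\bibitem{SJKW} M. Sprague, K. Julien, E. Knobloch and J. Werne, \emph{Numerical simulation of an asymptotically reduced system for rotationally constrained convection}, J. Fluid Mech. 551 (2006), 141--174.
\bibitem{Zh} F. Zheng, \emph{Finite-time blowup of the Euler equation without forcing}, arXiv:2610.02509.
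\bibitem{Zh2} F. Zheng, \emph{Finite-time blowup of the IPM equation from smooth initial data without forcing}, arXiv:2610.06544.
\end{thebibliography}
\end{document}
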